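\documentclass[abstract=true, DIV=14, parskip=half]{scrartcl}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\hO}{\widehat{O}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\polylog}{polylog}

\title{Non-adaptive shortest paths:\\ almost quadratic length suffices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A shortest path algorithm is \emph{non-adaptive} if its sequence of operations is chosen before the edge-weights are seen. When the only operation is edge relaxation, Hu and Kozma showed that a deterministic algorithm needs $(\frac12-o(1))n^3$ steps on the complete directed graph with $n$ vertices. We show that this cubic cost is due to the choice of operation, and that non-adaptivity itself costs almost nothing. For every $\eps>0$ there is a fixed sequence of $O(n^{2+\eps})$ additions, subtractions, and conditional assignments that computes single-source distances for \emph{all} real weights without negative cycles. It uses no jumps, no indirect addressing, and no randomness, and the exponent $2$ is optimal. The published algorithms of comparable speed are both adaptive and randomized.

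For non-negative real weights, and for polynomially bounded integer weights of either sign, the length drops to $n^2\polylog n$. In particular, directed reachability has Boolean circuits of this size.
\end{abstract}

\section{Introduction}

The algorithm of Bellman, Ford, and Moore~\cite{Bellman,Ford,Moore} finds the distances from a source $s$ in a directed graph with real edge-weights and no negative cycle. It keeps a label $x(v)$ for each vertex, and its only operation is the \emph{relaxation} $x(v)\leftarrow\min\{x(v),x(u)+w(u,v)\}$. Which edge is relaxed at which time can be settled without looking at the weights. An algorithm with this property is called \emph{non-adaptive}. It can be laid out as a circuit, or run on data that the executing party cannot read.

On the complete graph with $n$ vertices, the cost of non-adaptive relaxation is well understood. Yen's order~\cite{Yen} takes $(\frac12+o(1))n^3$ steps, and a randomized order of Bannister and Eppstein~\cite{BE} takes $(\frac13+o(1))n^3$. Eppstein~\cite{Eppstein} proved that $\Omega(n^3)$ steps are needed even with randomization. Hu and Kozma~\cite{HK} showed that Yen's constant is the best possible for deterministic sequences. They also argued that non-adaptivity is a model of computation in its own right, in which the true complexity of shortest paths should be determined.

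These lower bounds combine two restrictions: the sequence of operations is fixed, and every operation is a relaxation. We keep the first and drop the second. A \emph{non-adaptive program} is a fixed list of instructions of the forms
\[
z\leftarrow x+y,\qquad z\leftarrow x-y,\qquad z\leftarrow(x\text{ if }u\le v,\text{ otherwise }y),
\]
where all operands are registers named in the instruction. Registers hold real numbers, initially the edge-weights and the constants $0$ and $1$. The \emph{length} of a program is its number of instructions. The operations are those of the comparison-addition model, the usual setting for real weights. A relaxation takes two instructions.

Fast adaptive algorithms do not translate directly to this model. Dijkstra's algorithm, for instance, reads the row of the weight matrix that belongs to the vertex it has just settled. A program that can fetch an arbitrary row must touch the entire matrix, so the direct translation again has cubic length.

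\paragraph{Our results.}
We show (\S\,\ref{sec:neg}) that for every $\eps>0$, a single non-adaptive program of length $O(n^{2+\eps})$ computes the distances from $s$ for all real weights without negative cycles. Every program has length $\Omega(n^2)$, as it must read the weight of each edge that does not enter $s$. The deterministic non-adaptive complexity of single-source shortest paths is therefore $n^{2+o(1)}$. For non-negative real weights (\S\,\ref{sec:dijkstra}) and for polynomially bounded integer weights (\S\,\ref{sec:scaling}) we obtain length $n^2\polylog n$.

Our algorithms run on a machine with sequential tapes, which can be unrolled into a program (\S\,\ref{sec:tapes}). The main difficulty is that real weights can involve arbitrarily many scales, so that a scaling algorithm cannot visit them all. We jump directly to a scale at which the graph starts to fall apart. To find it, we first fit a potential to most of the edges, ignoring their directions (\S\,\ref{sec:fit}). We then correct the fit by $O(n^2/m)$ short runs of a Bellman-Ford/Dijkstra hybrid, where $m$ is the number of edges still under consideration (\S\,\ref{sec:core}). The proofs use one external result, the deterministic cut sparsifiers of Chuzhoy et al.~\cite{CGLNPS}.

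\paragraph{Further related work.}
For adaptive algorithms with real weights, the Bellman-Ford bound was first beaten by Fineman~\cite{Fineman}. Khanna and Song~\cite{KS} and Li, Li, and Zhang~\cite{LLZ} reached time $n^{2+o(1)}$, and Hair, Li, Li, and Zhang~\cite{HLLZ} reached $m^{1+o(1)}$. All these algorithms are randomized. Atalig et al.~\cite{Atalig} extended the cubic lower bound for relaxations to algorithms that may test certain simple inequalities. Circuits with only $\min$ and $+$ gates, surveyed by Jukna~\cite{Jukna}, lie between relaxation sequences and our programs.

In cryptography, an algorithm is called oblivious if its memory accesses have an input-independent \emph{distribution}~\cite{GO,BSA}. This is a weaker requirement, since addresses are still computed at run time. Parallel algorithms of sublinear depth, known for non-negative weights~\cite{KNS}, can be unrolled into subcubic programs by making a pass over the memory in each step. We know of no earlier deterministic program of length $n^{3-\Omega(1)}$ for general real weights, and of none of length $n^{2+o(1)}$ even for reachability.

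We build on the path covers of Haeupler, Jiang, and Saranurak~\cite{HJS} and the related decompositions of Li~\cite{Li}, and on the scaling method of Bernstein, Nanongkai, and Wulff-Nilsen~\cite{BNW}. Other borrowed ideas are credited where they are used.

\section{Tapes and sweeps}\label{sec:tapes}

Throughout, $n$ is a large power of two that bounds the number of input vertices, while $N\le n$ and $m$ are the numbers of vertices and edges of the graph at hand. Graphs have no loops, and no parallel edges except in \S\,\ref{sec:fit}. Fix a small rational $\eps>0$ and let $b=\lceil n^\eps\rceil$. The notation $\tO$ hides a power of $\log n$, whose exponent may depend on $\eps$. The notation $\hO$ additionally hides $n^{C\eps}$ for an absolute constant $C$. A number in $(0,1]$ is \emph{mild} if its reciprocal is $\tO(1)$.

A \emph{potential} $\varphi$ assigns real numbers to the vertices and defines the reduced weights $w_\varphi(u,v)=w(u,v)+\varphi(u)-\varphi(v)$. It is \emph{feasible} if these are non-negative. A closed walk has the same weight under $w$ and $w_\varphi$. The \emph{closure} of labels $x:V\to\mathbb R\cup\{\infty\}$ is
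\[
\delta(v)=\min_u\,\bigl(x(u)+\dist(u,v)\bigr),
\]
and a minimizing $u$ is an \emph{origin} of $v$. A \emph{round} relaxes all edges simultaneously.

A \emph{tape machine} has a deterministic finite control and a constant number of tapes, whose cells hold real numbers. In one step it may add, subtract, copy, or compare the cells under its heads, write $0$ or $1$, and move each head by one cell. The following is a simple form of the simulation of Pippenger and Fischer~\cite{PF}.

\begin{lemma}\label{lem:unroll}
The first $T$ steps of a tape machine can be simulated by a non-adaptive program of length $O(T\log^2T)$.
\end{lemma}

\begin{proof}
For each power of two $t$ we build a program $P_t$. It receives the control state and, for each tape, the $2t+1$ cells centered at the head. It returns the state and the contents of these cells after $t$ steps, and the displacement of each head. The program $P_1$ has constant length.

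The program $P_{2t}$ applies $P_t$ to the middle cells, rotates each array cyclically to bring the head back to the middle, applies $P_t$ again, undoes the rotation, and adds the displacements. A rotation by a computed amount consists of $O(\log 2t)$ conditional rotations by powers of two, each of length $O(t)$. Thus $|P_{2t}|\le 2|P_t|+O(t\log 2t)$.
\end{proof}

From now on, ``time'' means steps of a tape machine. Such a machine can perform arithmetic on polynomially bounded integers in time $\tO(1)$ and can represent $\infty$ by a flag. It can merge sort $k$ records in time $\tO(k)$. By sorting and scanning, it can perform a round, extract an induced subgraph, or contract the parts of a given partition in time $\tO(N+m)$. It handles recursion by keeping pending arguments on one stack and results on another. It can simulate $t$ steps of a word RAM in time $\tO(t^2)$, by scanning a list of address-value pairs in each step.

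We sometimes divide by a power of two. The number $y/2^j$ is stored as the pair $(y,j)$, and exponents are aligned by doubling. We will always have $j=O(\log^2 n)$, so this costs a factor $\tO(1)$.

A walk \emph{follows} a list $C_1,\dots,C_q$ of vertex sets if one can assign non-decreasing indices to its successive vertices, so that a vertex with index $i$ lies in $C_i$. The maximal subwalks of constant index are its \emph{parts}. Let $\vol(C)=\sum_{v\in C}(1+\deg v)$.

\begin{lemma}\label{lem:sweep}
Suppose that each $C_i$ has a subroutine that receives $G[C_i]$, the labels on $C_i$, and some data of its own, and may lower these labels. The subroutines can be run in order so that, for all $i<j$, every edge from $C_i$ to $C_j$ is relaxed between the $i$-th and the $j$-th call. Apart from the calls, this takes time $\tO(N+m+\sum_i\vol(C_i)+\text{size of the data})$.
\end{lemma}

\begin{proof}
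Drop the empty sets and restrict the graph to the union of the others. Process the first half of the list recursively, write the labels back, perform a round, and process the second half. Each of the $O(\log q)$ levels of the recursion obeys the time bound.
\end{proof}

We call this a \emph{sweep}. If each subroutine computes the closure within its set, then a sweep achieves $x(v)\le x(u)+w(P)$ for every walk $P$ from $u$ to $v$ that follows the list, where $x(u)$ is the label before the sweep.

\section{Non-negative weights}\label{sec:nonneg}

In this section all edge-weights are non-negative. We first solve this case (\S\,\ref{sec:dijkstra}), and then develop two tools for the general one (\S\,\ref{sec:cover} and \S\,\ref{sec:queries}).

\subsection{A nearly quadratic bound}\label{sec:dijkstra}

\begin{theorem}\label{thm:nonneg}
For non-negative real weights, single-source distances are computed by a non-adaptive program of length $n^2\polylog n$.
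\end{theorem}

This follows from Lemma~\ref{lem:unroll} and the case $k=N$ of the next lemma. That $k$ steps of a graph search need only $k$ edges per vertex is familiar from parallel and streaming algorithms~\cite{Spencer,KM,KNS}. We apply this observation recursively.

\begin{lemma}\label{lem:dijkstra}
Given labels $x$, the first $k$ vertices settled by Dijkstra's algorithm can be found, in order and with their values $\delta$, in time $\tO(m+Nk)$.
\end{lemma}

\begin{proof}
Represent the finite labels as edges from an extra vertex, settled at value $0$. A step of Dijkstra's algorithm finds the edge $(u,v)$ from a settled to an unsettled vertex that minimizes $\delta(u)+w(u,v)$, and settles $v$.

Let $k$ be a power of two. We describe a procedure that performs $k$ steps. It receives the current state and, for \emph{every} vertex, the sorted list of its $k$ lightest edges to unsettled vertices (all of them, if there are fewer). For $k=1$ a scan suffices. Otherwise, we recurse on the first $k/2$ entries of each list, and then delete from the lists the edges into the newly settled vertices. Each list loses at most $k/2$ entries. Its first $k/2$ remaining entries are therefore a valid input for a second recursive call. The time satisfies $T(k)=2T(k/2)+\tO(Nk)$.
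\end{proof}

By passing to reduced weights, Lemma~\ref{lem:dijkstra} also computes closures in time $\tO(N^2)$ in any graph for which a feasible potential is known.

\subsection{Path covers}\label{sec:cover}

The next lemma is essentially the ball-growing construction of~\cite{HJS,Li}; what we add is its implementation on tapes. A \emph{measure} $\mu$ assigns polynomially bounded non-negative integers to the vertices. We allow a constant number of measures, and always include the one that counts vertices.

\begin{lemma}\label{lem:cover}
For every mild $\kappa$ there is a power of two $\beta=O(\kappa^{-1}\log^2n)$ for which the following holds. Given $G$ and $d>0$, one can compute in time $\tO(N^2)$ a list $C_1,\dots,C_q$ such that:
\begin{enumerate}[(i)]
\item $\dist_G(u,v)\le\beta d$ whenever $u,v$ lie in the same $C_i$;
\item every walk of weight at most $d$ follows the list;
\item $\sum_i\mu(C_i)\le(1+\kappa)\mu(V)$ for each given measure $\mu$.
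\end{enumerate}
If all weights are zero, the sets are the strongly connected components in topological order.
\end{lemma}

We call such a list a \emph{$d$-cover}. Unless stated otherwise, $\kappa=1/\log n$.

\begin{proof}
Let $\kappa'=\kappa/(C\log n)$ for a large constant $C$. We start with the list $(V)$ and refine its sets. To refine a set $U$, put $R=U$ and repeat the following while $R$ is non-empty.

Pick $v\in R$. Let $X^\circ\subseteq X$ be the sets of vertices within distance $td$ and $(t+1)d$ from $v$ in $G[R]$. Here $t\ge0$ is the least integer for which $\mu(X)\le(1+\kappa')\mu(X^\circ)$ holds for all measures. Since the measures are polynomially bounded, $t=O(\log n/\kappa')$. Define $Y^\circ\subseteq Y$ in the same way, using distances \emph{to} $v$.
\begin{itemize}
\item Suppose that the smaller of $X,Y$ has at most $\frac34|U|$ vertices. If it is $X$, replace $R$ in the list by $(R\setminus X^\circ,\,X)$ and continue with $R\setminus X^\circ$. If it is $Y$, replace $R$ by $(Y,\,R\setminus Y^\circ)$ and continue with $R\setminus Y^\circ$.
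\item Otherwise, replace $R$ by $(R\setminus X^\circ,\;X\cap Y,\;X\setminus Y^\circ)$, declare $X\cap Y$ final, and stop.
\end{itemize}
Every non-final set produced has at most $\frac34|U|$ vertices; in the second case this is because $|X^\circ|,|Y^\circ|>\frac38|U|$. We refine these sets recursively, dropping empty ones.

Any two vertices of a final set are connected through $v$, which gives (i). A walk of weight at most $d$ in $G[R]$ stays in $X$ from its first visit to $X^\circ$ on, and lies in $Y$ up to its last visit to $Y^\circ$. Each replacement therefore preserves (ii). Refining $U$ increases the total measure by at most $2\kappa'\mu(U)$, because the sets removed from $R$ are disjoint. There are $O(\log n)$ levels, so (iii) holds. For zero weights we have $X=X^\circ$ and $Y=Y^\circ$. The sets are then disjoint, and the last claim follows from (i) and (ii).

It remains to refine $U$ in time $\tO(|U|^2)$. For each power of two $k$ we keep a table that lists, for each vertex, its $2k$ lightest edges to $R$ and its $2k$ lightest edges from $R$, as of the last refresh of the table. The largest table holds all edges. Any other table is refreshed from the next larger one as soon as more than $k$ vertices have left $R$ since its last refresh, with larger tables treated first. Thus table $k$ always contains the $k$ lightest edges for the current $R$. The tables are stored in order of size, so reaching and refreshing table $k$ takes time $\tO(k|U|)$. This happens at most $|U|/k$ times.

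To find the smaller of $X,Y$, apply Lemma~\ref{lem:dijkstra} in both directions to table $k$, for $k=2,4,8,\dots$, until $k>\min\{|X|,|Y|\}$. This takes time $\tO(k|U|)$. In the first case above it removes at least $k/4$ vertices from $R$. The second case occurs only once, so there we can afford to compute both sets in full.
\end{proof}

\subsection{Repeated queries}\label{sec:queries}

In \S\,\ref{sec:core} we compute about $N^2/m$ closures in the same graph, so each must cost about $m$ rather than $N^2$.

\begin{lemma}\label{lem:queries}
After preprocessing $G$ in time $\hO(N^2)$, the closure of any labels, with origins, can be computed in time $\hO(N+m)$.
\end{lemma}

Call a path \emph{tight} if $\delta$ increases along each of its edges by the weight of that edge. Every vertex with finite $\delta$ is the end of a tight path that starts at a vertex with $x=\delta$. It therefore suffices to propagate correct labels along tight paths.

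\paragraph{Windows.}
Suppose that we have an \emph{estimate with error $\rho>0$}, that is, a function $p$ with $\delta\le p\le\delta+\rho$. Ignore the vertices with $p=\infty$. Let $a_1$ be the least value of $p$, and let $a_{j+1}$ be the least value exceeding $a_j+\rho$. The \emph{windows} are the sets $W_j=\{v:|p(v)-a_j|\le\rho\}$. Each vertex lies in at most two windows, and $a_j-2\rho\le\delta\le a_j+\rho$ on $W_j$.

Every tight path follows the list of windows. Indeed, give a vertex $v$ of the path the largest index $j$ such that $p(u)\ge a_j$ for some $u$ at or before $v$. Then $p(v)\le a_j+\rho$ by maximality, and $p(v)\ge\delta(v)\ge\delta(u)\ge a_j-\rho$.

The next lemma turns an estimate into exact values. As in~\cite{MM,GT}, approximate distances tell us which vertices will be needed soon. They come from nested decompositions, in the manner of~\cite{AHW,DAG}.

\begin{lemma}\label{lem:refine}
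Suppose that all weights are at least $\theta>0$, and let $\theta\le\rho\le n^{O(1)}\theta$. After preprocessing in time $\tO(N^2)$, the closure of any labels can be computed from an estimate with error $\rho$ in time $\tO(N+m)$.
\end{lemma}

\begin{proof}
We define lists $\mathcal L(U,d)$ of sets, each set carrying a \emph{bound}. The list $\mathcal L(U,\theta)$ consists of the singletons of $U$, with bound $0$. For $d=2\theta,4\theta,\dots$, take a $d$-cover $C_1,\dots,C_q$ of $G[U]$, with the degrees in $G$ as a measure. Give its sets the bound $\beta d$, and put
\[
\mathcal L(U,d)=C_1,\ \mathcal L(C_1,d/2),\ \dots,\ C_q,\ \mathcal L(C_q,d/2).
\]
The preprocessing computes $\mathcal L=\mathcal L(V,D)$ for the least $D=2^i\theta$ exceeding $3\rho$. There are $O(\log n)$ levels, so this takes time $\tO(N^2)$. Let $c(v)$ be $1+\deg v$ times the number of sets containing $v$. By Lemma~\ref{lem:cover}(iii), $\sum_vc(v)=\tO(N+m)$.

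Let $\alpha=2\beta$. Every walk in $G[U]$ of weight less than $d$ follows $\mathcal L(U,d)$ in such a way that each part has weight at least $1/\alpha$ times the bound of its set. For $d=\theta$ the walk is a single vertex. Otherwise, split it along the cover, keep the parts of weight at least $d/2$, and apply induction to the others.

A \emph{rough sweep} on a set $U$ is a sweep of $G[U]$ along the sets $C\cap U$, for $C$ in $\mathcal L$. Its subroutine caps the labels in $C\cap U$ at their minimum plus the bound of $C$. We store with each vertex the positions of its sets, so a rough sweep takes time $\tO(c(U))$. Labels never fall below $\delta$, since the bounds are upper bounds on distances in $G$. For every walk $P$ in $G[U]$ from $u$ to $v$ with $w(P)<D$, a rough sweep achieves $x(v)\le x(u)+\alpha w(P)$.

The procedure $\textsc{Settle}(U,a,\Delta)$ does nothing if $U=\emptyset$ or $\Delta=\theta$. Otherwise:
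\begin{enumerate}[1.]
\item Perform a rough sweep on $U$, and let $U'=\{v\in U: a\le x(v)<a+\alpha\Delta\}$.
\item Call $\textsc{Settle}(U',a,\Delta/2)$, perform a round in $G[U']$, and call $\textsc{Settle}(U',a+\Delta/2,\Delta/2)$.
\end{enumerate}
Consider a tight path in $U$ on which $a\le\delta<a+\Delta$, and whose first vertex has the correct label. We claim that the call corrects all its labels. For $\Delta=\theta$ the path is a single vertex. Otherwise the path lies in $U'$, by the guarantee of the rough sweep. The first recursive call handles its vertices with $\delta<a+\Delta/2$, the round handles the next edge, and the second call handles the rest.

A sweep along the windows, with subroutines $\textsc{Settle}(W_j,a_j-2\rho,D)$, therefore computes $\delta$. For the time bound, fix a window and a value of $\Delta$. From one call to the next, $a$ grows by at least $\Delta$, while labels only decrease. Hence a vertex belongs to $U'$ in at most $\alpha$ of these calls. We charge each recursive call to the set $U'$ of its parent, for a total of $\tO(\alpha\sum_vc(v))$.
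\end{proof}

To obtain the estimates we contract light strongly connected subgraphs, as in hierarchy-based algorithms~\cite{Hagerup}.

\begin{proof}[Proof of Lemma~\ref{lem:queries}]
Set isolated vertices aside and let $r=\max\{1,\lfloor N/b\rfloor\}$. The \emph{$\lambda$-classes} are the strongly connected components formed by the edges of weight at most $\lambda$. By binary search, find the least edge-weight $\lambda$ for which some $\lambda$-class has more than $r$ vertices. If there is none, then a query is a sweep along the strongly connected components of $G$, with recursive queries as subroutines.

Otherwise, contract all $\lambda$-classes, keeping the lightest of any parallel edges. Preprocess the resulting graph $G'$ in the same way, \emph{with the same $r$}. A query first gives each class its least label and computes the closure $p$ in $G'$. A simple path in $G'$ expands to a path in $G$ by adding fewer than $n$ edges of weight at most $\lambda$. Hence $p\le\delta\le p+n\lambda$, and if $\lambda=0$ we are done.

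If $\lambda>0$, let $d=\lambda/(2\beta)$, $\rho=d/4$, and $\theta=\rho/n$. The closure $\delta'$ under the weights $w+\theta$ satisfies $\delta\le\delta'\le\delta+\rho$. The function $p+n\lambda+\rho$ estimates $\delta'$ with error $2n\lambda$, so Lemma~\ref{lem:refine} yields $\delta'$. We then use $\delta'$ as an estimate of $\delta$ and form its windows. The part of a tight path within one window has weight at most $3\rho<d$, so it follows a precomputed $d$-cover of $G$.

For each window in turn, list the sets of this cover that meet it. A sweep along the resulting list, with recursive queries on the graphs $G[C]$ as subroutines, computes $\delta$. Origins are passed along with the labels. Since $\delta$ varies by at most $\beta d$ on each set $C$, each set is listed $O(\beta)$ times.

We now bound the cost. Each contraction removes at least $r$ vertices, so the chain $G,G',\dots$ has at most $N/r+1=O(b)$ members. Distances within a set $C$ are at most $\lambda/2$. Thus $C$ lies in a $\lambda$-class, and $|C|\le r$ by the minimality of $\lambda$. As measures for the cover we use the degree, and the degree within the $\lambda$-class. The first bounds the overhead of the sweep by $\tO(N+m)$. By the second, the graphs $G[C]$ together have at most twice as many edges as the classes, and the edges of the classes are absent from $G'$.

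Over the whole chain, the recursive instances thus have at most $r$ vertices each and $O(m)$ edges in total. Their squared vertex counts sum to $O(N^2)$, and each is queried $O(\beta)$ times. The remaining work is $\tO(bN^2)$ for preprocessing and $\tO(b(N+m))$ per query, and the latter also bounds the size of the stored data. As the recursion has depth $O(1/\eps)$, the lemma follows.
\end{proof}

\section{Negative weights}\label{sec:neg}

We now allow arbitrary real weights. Our main result is the following.

\begin{theorem}\label{thm:main}
For every $\eps>0$ and every $n$ there is a non-adaptive program of length $O(n^{2+\eps})$ that computes the distances from $s$ in the complete directed graph on $n$ vertices, for all real edge-weights without negative cycles.
\end{theorem}

The proof occupies the next four subsections. Its goal is a feasible potential, after which Lemma~\ref{lem:dijkstra} applies.

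\subsection{Scaling}\label{sec:scaling}

The following step is that of~\cite{BNW}, in the deterministic form of~\cite{HJS,Li}.

\begin{lemma}\label{lem:scale}
Suppose that $G$ has no negative cycle and that $w\ge-2\theta$ for some $\theta>0$. Then a potential $\psi$ with $w_\psi\ge-\theta$ can be computed in time $\tO(N^2)$.
\end{lemma}

\begin{proof}
Let $w'=w+\theta$ and $\ell=w+2\theta\ge0$. Say that $U$ has \emph{rank $j$} if every simple path $P$ in $G[U]$ with $w'(P)\le0$ has at most $2^j\beta$ edges. The set $V$ has rank $\log n$. For a set $U$ of rank $j$, we compute the closure of the all-zero labels in $G[U]$ under $w'$. This closure is a feasible potential for $w'$ on $G[U]$. For $j=0$, it suffices to perform $\beta$ rounds.

For $j>0$, take a $d$-cover of $G[U]$ under $\ell$, with $d=2^{j-1}\theta$. Its sets have rank $j-1$. Indeed, a path with $k$ edges and $w'(P)\le0$ has $w(P)\le-k\theta$. If it lies in a set of the cover, it can be closed by a path of $w$-weight at most $\beta d$. Since there are no negative cycles, $k\le2^{j-1}\beta$. Recursion thus gives feasible potentials for all the sets, and lets us compute closures within them.

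A simple path in $G[U]$ with $w'(P)\le0$ has $\ell(P)\le2^j\beta\theta=2\beta d$. It splits greedily into at most $2\beta$ subpaths of $\ell$-weight at most $d$, separated by single edges. It therefore suffices to repeat $2\beta$ times a sweep along the cover, followed by a round. The sets on each level of the recursion have total size $O(N)$, which gives the time bound.
\end{proof}

\begin{theorem}\label{thm:int}
For integer weights of absolute value $n^{O(1)}$ without negative cycles, single-source distances are computed by a non-adaptive program, and by a Boolean circuit, of size $n^2\polylog n$.
\end{theorem}

\begin{proof}
Applying Lemma~\ref{lem:scale} $O(\log n)$ times to the weights $nw$ gives a feasible potential for $nw+1$. Compute the distances under $nw+1$, divide by $n$, and round down. All numbers that occur, also in Lemma~\ref{lem:unroll}, are integers of $O(\log n)$ bits.
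\end{proof}

\subsection{Fitting a potential}\label{sec:fit}

In this subsection $G$ may have parallel edges and negative cycles. A potential $\varphi$ \emph{misses} an edge $e$ at tolerance $\lambda$ if $|w_\varphi(e)|>\lambda$. We call $\psi$ an \emph{$(\eta,\tau,c)$-fit} if the following holds for all $\lambda\ge0$: whenever some potential misses at most $\eta m$ edges at tolerance $\lambda$, then $\psi$ misses at most $\tau m$ edges at tolerance $n^c\lambda$. Note that the algorithm is not told $\lambda$.

\begin{lemma}\label{lem:fit}
For every mild $\tau$ there are a mild $\eta$ and a constant $c$ such that an $(\eta,\tau,c)$-fit of any graph with $m\le N^2$ edges can be computed in time $\hO(N^2)$.
\end{lemma}

We first give a slower algorithm, and then apply it to small pieces of the graph.

\paragraph{A fit in time $\tO(m^2)$.}
This is region growing, as used for unique games~\cite{GupT}. Ignore edge directions and isolated vertices, and measure distance by the number of edges. The \emph{size} of a vertex set is the sum of its original degrees. Let $\xi=\tau/(4\log_2 2m)$, let $L=\lceil C\tau^{-1}\log^2n\rceil$ for a large constant $C$, and let $\eta=\tau/(4L+2)$.

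We delete edges over time and maintain a partition of the vertices into \emph{regions} with no remaining edges between them. Each region has a root, and initially there is one region. Whenever a vertex is farther than $L$ from the root of its region, the balls of radius $\lfloor L/2\rfloor$ around the two are disjoint. One of them has at most half the size of the region. It contains a smaller concentric ball whose size grows by a factor at most $1+\xi$ when the radius grows by one. We make that ball a new region, delete the edges leaving it, and choose roots for both regions. A vertex is on the smaller side at most $\log_22m$ times, so at most $\tau m/2$ edges are ever deleted in this way.

When no such vertex remains, we take breadth-first trees from the roots and a potential $\psi$ with $w_\psi=0$ on all tree edges. Its \emph{score} is the largest value of $|w_\psi|$ on a remaining edge. We record $\psi$, and stop if the score is zero. Otherwise we delete the fundamental cycle of an edge attaining the score, and restore the regions. After at most $\lfloor\eta m\rfloor+1$ records we return the one with the least score. There are $O(m)$ splits and records, each taking time $\tO(mL)$.

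Suppose that $\varphi$ misses at most $\eta m$ edges at tolerance $\lambda$, and that no score is zero. The deleted cycles are edge-disjoint, so $\varphi$ misses no edge of one of them. The signed sum of weights around a cycle does not depend on the potential, so the corresponding score is at most $n\lambda$. At most $\tau m/2+(2L+1)\eta m=\tau m$ edges are deleted before any record. Hence the result is an $(\eta,\tau,1)$-fit.

\paragraph{Reducing the number of edges.}
We use the following consequence of the deterministic spectral sparsifiers of Chuzhoy, Gao, Li, Nanongkai, Peng, and Saranurak.

\begin{lemma}[\cite{CGLNPS}]\label{lem:sparsifier}
For every fixed $\eps>0$ there is a deterministic word RAM algorithm that, given an undirected multigraph with $k$ vertices and $t$ edges, computes in $O(t^{1+\eps})$ steps a graph on the same vertices with $k\polylog t$ edges and positive capacities. The capacity of every cut is at least the number of original edges in the cut, and at most $\polylog t$ times that number.
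\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:fit}]
If $m\le b^2N$, use the slow algorithm. Otherwise let $k=\lceil b^2N^2/m\rceil\le N$, and split the vertices into $\lceil N/k\rceil$ groups of at most $k$. Split the edges between each pair of groups, and within each group, into as few \emph{chunks} of at most $b^2k$ edges as possible. There are at most $5m/(b^2k)$ chunks, each on at most $2k$ vertices.

For each chunk $Q$, compute a sparsifier by simulating the algorithm of Lemma~\ref{lem:sparsifier}. Also compute an $(\eta_1,\tau_1,1)$-fit $\psi_Q$ by the slow algorithm, with $\tau_1$ chosen below. Each chunk takes time $\hO(k^2)$, for a total of $\hO(N^2)$.

Let $\gamma=\tO(1)$ be such that each sparsifier has at most $\gamma k$ edges and distorts cuts by at most $\gamma$. For any function $f$ on the vertices of a chunk and any $t\ge0$, we have:
\begin{enumerate}[(a)]
\item if $f$ differs by more than $t$ across $z$ edges of the chunk, then it differs by more than $nt$ across capacity at most $\gamma z$ in the sparsifier;
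\item if $f$ differs by more than $t$ across capacity $z$ in the sparsifier, then it differs by more than $nt$ across at most $z$ edges of the chunk.
\end{enumerate}
In both cases, form the connected components of the edges across which $f$ differs by at most $t$, and add up the cuts around these components.

We build a graph $G'$ on the same vertices. An edge $uv$ of capacity $y$ in the sparsifier of $Q$ contributes $\lfloor y/b\rfloor$ parallel edges $(u,v)$ of weight $\psi_Q(v)-\psi_Q(u)$. Under a potential $\varphi$, their reduced weight is the difference of $\varphi-\psi_Q$ between $u$ and $v$. The sparsifiers have at most $5\gamma m/b^2$ edges, of total capacity between $m$ and $\gamma m$. As $n$ is large, the number $m'$ of edges of $G'$ satisfies
\[
m/(2b)\le m'\le\gamma m/b\le m/\sqrt b .
\]
Recursively compute an $(\eta',\tau/(2\gamma),c')$-fit $\psi$ of $G'$, and return it. We choose $\tau_1=\min\{\eta'/(6\gamma),\tau/8\}$ and $\eta=\tau_1\eta_1$. The recursion has depth $O(1/\eps)$. By induction on this depth, all parameters can be fixed in advance and are mild.

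Suppose that $\varphi$ misses at most $\eta m$ edges of $G$ at tolerance $\lambda$. The chunks in which it misses more than an $\eta_1$ fraction contain at most $\tau_1m$ edges. Hence at most $2\tau_1m$ edges are missed at tolerance $n\lambda$ by the potential $\psi_Q$ of their chunk. The functions $\varphi-\psi_Q$ therefore differ by more than $2n\lambda$ across at most $3\tau_1m$ edges. By (a), $\varphi$ misses at most $3\gamma\tau_1m/b\le\eta'm'$ edges of $G'$ at tolerance $2n^2\lambda$.

It follows that $\psi$ misses at most $\tau m'/(2\gamma)\le\tau m/(2b)$ edges of $G'$ at tolerance $\lambda'=2n^{c'+2}\lambda$. Allowing for the rounding, the functions $\psi-\psi_Q$ differ by more than $\lambda'$ across total capacity at most $\tau m/2+5\gamma m/b\le3\tau m/4$. By (b), $\psi$ misses at most $3\tau m/4+2\tau_1m\le\tau m$ edges of $G$ at tolerance $n\lambda'+n\lambda$.
\end{proof}

\subsection{Finding the right scale}\label{sec:core}

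From now on, fix a mild $\eta\le1/50$ and a constant $c_0$ for which Lemma~\ref{lem:fit} gives an $(\eta,\frac12,c_0)$-fit. Let $c=c_0+1$.

Write $\dist_t(u,v)$ for the least weight of a walk from $u$ to $v$ with at most $t$ negative edges. The labels $\min_u(x(u)+\dist_t(u,v))$ are obtained from $t+1$ closures in the subgraph of non-negative edges, with a round on the negative edges between consecutive closures~\cite{DI}.

Let $G$ be strongly connected, with $N\ge2$ and no negative cycle, and let $h=\tO(1)$ be a positive integer. For the analysis only, fix a feasible potential $\varphi$. A set $F$ of edges is a \emph{$\sigma$-cluster} if:
\begin{itemize}
\item $F$ forms a strongly connected subgraph, and $w_\varphi\le\sigma$ on $F$;
\item $\dist_h(u,v)\le\varphi(v)-\varphi(u)+\sigma$ for all vertices $u,v$ of $F$.
\end{itemize}
The cluster is \emph{dominant} if $|F|\ge(1-\eta)m$. The next lemma finds a scale at which half of the graph still holds together, but not far below which no dominant cluster exists.

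\begin{lemma}\label{lem:core}
In time $\hO(N^2)$ one can compute a potential $\psi$, a number $\lambda\ge0$, and a vertex set $A$ such that:
\begin{enumerate}[(i)]
\item $A$ contains both ends of at least $m/2$ edges, and is strongly connected by edges with $w_\psi\le\lambda$;
\item if $G$ has a dominant $\sigma$-cluster, then $\lambda\le n^c\sigma$.
\end{enumerate}
\end{lemma}

The idea is to propagate labels from many sources at once, starting from a fit. On a cluster the labels soon stabilize, unless some source was given too low a value. In that case its in-neighbors have too low a value as well, and we can discard many edges at once.

\begin{proof}
Compute an $(\eta,\frac12,c_0)$-fit $\psi_0$. Let $M=\lceil m/2\rceil$, and let $K$ consist of the $M$ edges with the least $|w_{\psi_0}|$. Split $K$ into at most $2N$ \emph{rows}, each consisting of at most $\lceil m/N\rceil\le2m/N$ edges with a common tail. Each row has a counter, initially zero, and is \emph{active} while its counter is below $M$. Let $D=\lceil m/(8N)\rceil$. A vertex is a \emph{source} if at least $D$ active rows have an edge into it. Initially there is a source, as $M>N(D-1)$. While there is one, we perform the following \emph{trial}.
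\begin{enumerate}[1.]
\item For $t=h,2h,3h$ compute $x_t(v)=\min_y(\psi_0(y)+\dist_t(y,v))$, where $y$ ranges over the sources.
\item Define the \emph{gap} of an edge with head $v$ as $x_h(v)-x_{3h}(v)$, or as $\infty$ if $x_h(v)=\infty$. The $M$ edges with the largest gaps are the \emph{witnesses}. The least of their gaps is the \emph{score} of the trial.
\item For each witness, with head $v$, take a source $y$ that attains $x_{3h}(v)$. Add one to the counters of $D$ rows that have an edge into $y$ and were active at the start of the trial.
\end{enumerate}
Let $\psi$ be the function $x_{2h}$ of a trial with the least score, with infinite values replaced by zero. By binary search over the values of $w_\psi$, find the least $\lambda\ge0$ for which a set $A$ as in (i) exists. Such a $\lambda$ exists because $G$ is strongly connected.

A trial adds $DM$ to the counters, and no counter reaches $2M$. There are thus at most $4N/D=O(N^2/m)$ trials. With Lemma~\ref{lem:queries} applied to the non-negative edges, and with the witnesses grouped by their sources, each trial takes time $\hO(m)$. This proves the time bound.

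For (ii), let $F$ be a dominant $\sigma$-cluster. Then $\varphi$ misses at most $\eta m$ edges at tolerance $\sigma$, so $|w_{\psi_0}|\le\sigma'$ on $K$, where $\sigma'=n^{c_0}\sigma$. We claim that some trial has score at most $2\sigma'+2\sigma$. Suppose not.

We first show that \emph{a row that has an edge of $F$ into a current source is not incremented by a witness in $F$}. Suppose that a witness in $F$ with head $v$ selects the source $y$ and increments a row containing both $(u,y)$ and $(u,z)$, where $(u,z)\in F$ and $z$ is a source. Write $g=\psi_0-\varphi$. Since $z$ and $v$ are vertices of $F$, and $\varphi$ is feasible,
\[
x_h(v)\le\varphi(v)+g(z)+\sigma
\qquad\text{and}\qquad
x_{3h}(v)\ge\varphi(v)+g(y).
\]
Comparing the two reduced weights on each of the two edges gives
\[
g(u)-g(y)=w_{\psi_0}(u,y)-w_\varphi(u,y)\le\sigma',
\qquad
g(z)-g(u)=w_\varphi(u,z)-w_{\psi_0}(u,z)\le\sigma+\sigma'.
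\]
The witness thus has gap at most $2\sigma'+2\sigma$, a contradiction.

Next we count the edges $(u,z)\in K\cap F$. Consider the first moment between trials at which $z$ is not a source. At this moment at most $D-1$ edges into $z$ lie in active rows. Over all $z$, this accounts for fewer than $m/8$ edges. For any other edge of $K\cap F$, its row received at least $M$ increments in trials in which $z$ was a source, all from witnesses outside $F$. Such witnesses cause at most $(4N/D)\cdot\eta m\cdot D$ increments altogether. So there are at most $8\eta N$ such rows, with at most $16\eta m$ edges. We obtain
\[
m/2-\eta m\;\le\;|K\cap F|\;<\;m/8+16\eta m,
\]
which is false for $\eta\le1/50$. This proves the claim.

In the trial that defines $\psi$, at least $m/2$ edges have gap at most $2\sigma'+2\sigma$. One of them lies in $F$; let $u$ be its head. Writing $g_t=x_t-\varphi$, every vertex $v$ of $F$ satisfies
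\[
g_{3h}(u)-\sigma\;\le\;g_{2h}(v)\;\le\;g_h(u)+\sigma .
\]
Thus $\psi-\varphi$ varies by at most $2\sigma'+4\sigma$ on the vertices of $F$, and $w_\psi\le2\sigma'+5\sigma\le n^c\sigma$ on $F$. As $F$ is strongly connected and has at least $m/2$ edges, (ii) follows from the minimality of $\lambda$.
\end{proof}

\subsection{Halving the number of negative edges}\label{sec:halve}

\begin{lemma}\label{lem:halve}
Suppose that $G$ has $k$ negative edges and no negative cycle. In time $\hO(N^2)$ one can compute a set $R$ of at most $k/2$ negative edges and a feasible potential for $G-R$.
\end{lemma}

Counting only a shrinking set of edges in distances, and passing the cut edges on to the next phase, is reminiscent of the decremental strong connectivity algorithm of Bernstein, Probst, and Wulff-Nilsen~\cite{BPW}. We need one more tool, to combine the potentials of the pieces.

\begin{lemma}\label{lem:glue}
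Let $w_\psi\ge-\theta$, where $\theta\ge0$, and call an edge \emph{light} if $w_\psi\le n^2\theta$. Let $Z_1,\dots,Z_q$ be a partition of the vertices such that no light edge leads from a later to an earlier part. Given a feasible potential for the light edges inside each part, one can compute a feasible potential for $G$ in time $\tO(N^2)$.
\end{lemma}

\begin{proof}
For $v\in Z_j$, let $\pi(v)$ be the least $w_\psi$-weight of a path of light edges inside $Z_j$ that ends at $v$. We compute it by Lemma~\ref{lem:dijkstra}, and $-(n-1)\theta\le\pi(v)\le0$. Let $\chi(v)=\psi(v)+\pi(v)-jn\theta$. An edge $(u,v)$ from $Z_i$ to $Z_j$ has
\[
w_\chi(u,v)=w_\psi(u,v)+\pi(u)-\pi(v)+(j-i)n\theta .
\]
For a light edge with $i=j$, this is non-negative by the definition of $\pi$. For $i<j$ it is at least $-\theta-(n-1)\theta+n\theta=0$. For an edge that is not light it is at least $n^2\theta-(n-1)\theta-(n-1)n\theta\ge0$.
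\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:halve}]
Let $J=\lceil2\ln n/\eta\rceil+1$ and $\kappa=1/(4J)$. Let $h$ be the value $\beta$ that Lemma~\ref{lem:cover} gives for this $\kappa$. We describe a recursive procedure that \emph{discards} some negative edges of a subgraph and returns a feasible potential for the rest of it. All calls use the same weights $w$, and ``negative'' always refers to $w$.

The procedure treats the strongly connected components separately. It combines the results by Lemma~\ref{lem:glue}, with $\psi=0$ and $\theta=\max|w|$. Single vertices need no work. So let $G$ now denote a strongly connected graph with $N\ge2$ vertices and $m$ edges, of which $k$ are negative.

\emph{Step 1: a core with a thin boundary.}
Obtain $\psi,\lambda,A$ from Lemma~\ref{lem:core}. Every walk between two vertices of $A$ has $w_\psi$-weight at least $-n\lambda$, since it can be closed by a path of $w_\psi$-weight at most $n\lambda$. For $i\ge0$ let
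\[
p_i(v)=\min_{a\in A}\bigl(\psi(a)+\dist_{ih}(a,v)\bigr),\qquad
q_i(v)=\min_{a\in A}\bigl(\dist_{ih}(v,a)-\psi(a)\bigr),
\]
and let $A_i=\{v:p_i(v)+q_i(v)\le i\lambda\}$. Then $A\subseteq A_0\subseteq A_1\subseteq\cdots$. By the pigeonhole principle, we can choose $i<\lceil2/\kappa\rceil$ such that $A_{i+1}\setminus A_i$ contains at most $\kappa N$ vertices and the tails of at most $\kappa k$ negative edges.

\emph{Step 2: outside the core.}
Let $B=V\setminus A_i$. Recurse on $G[B]$, which has at most $m/2$ edges, and let $G_1$ be $G$ without the edges discarded there. Define $\psi_1=p_i$ on $A_i$. On $B$, start from the label $\max_A\psi+\sum_e|w(e)|$, relax the edges from $A_i$ to $B$, and let $\psi_1$ be the closure in $G_1[B]$. It is computed using the potential returned by the recursive call.

Edges of $G_1$ into $B$ now have $w_{\psi_1}\ge0$. Moreover, $\psi_1(u)\ge\min_{a\in A}(\psi(a)+\dist_G(a,u))$ for every $u$. For an edge $(u,v)$ into $A_i$, the bound on walks between vertices of $A$ therefore gives $\psi_1(u)+w(u,v)+q_i(v)\ge-n\lambda$. Since $\psi_1(v)+q_i(v)\le i\lambda$, all edges of $G_1$ satisfy $w_{\psi_1}\ge-(n+i)\lambda$. If $\lambda=0$, we return $\psi_1$.

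\emph{Step 3: a finer scale.}
Let $\theta=\lambda/n^{c+4}$, where we take $c$ to be an integer. Applying Lemma~\ref{lem:scale} $O(\log n)$ times gives a potential $\psi_2$ with $w_{\psi_2}\ge-\theta$ on $G_1$. Let $T$ be the subgraph of $G_1$ formed by the edges with $w_{\psi_2}\le n^2\theta$.

Give the negative edges of $T$ length $1$ and its other edges length $0$. Compute a $1$-cover of $T$ with parameter $\kappa$, using as a measure the number of negative edges leaving a vertex. Discard the negative edges of $T$ whose tail lies in more than one set. By Lemma~\ref{lem:cover}(iii), there are at most $\kappa k$ of them. Let $Z_1,\dots,Z_q$ be the strongly connected components of the rest of $T$, in topological order, and let $F_j$ be the edge set of the component $Z_j$.

Any two vertices of $Z_j$ are joined by a path in $T$ with at most $h$ negative edges. This is clear if $F_j$ has no negative edge. Otherwise, take a closed walk through all edges of $F_j$, and cut it at the tails of its negative edges. Each piece has length $1$, so it follows the cover, and each of its two ends lies in only one set. The indices of these sets cannot decrease around the closed walk, so they are all equal. Hence $Z_j$ lies in a single set of the cover, and Lemma~\ref{lem:cover}(i) applies.

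Consequently, for all $u,v\in Z_j$,
\begin{equation}\label{eq:roundtrip}
\dist_h(u,v)+\dist_h(v,u)\le2n^3\theta<\lambda/n^c .
\end{equation}
Also, every edge of $F_j$ lies on a cycle of weight at most $n^3\theta$. Since $w_\varphi\ge0$, it follows that each non-empty $F_j$ is a $2n^3\theta$-cluster of $G$. By Lemma~\ref{lem:core}(ii), it has fewer than $(1-\eta)m$ edges.

\emph{Step 4: inside the core.}
Recurse on each graph $(Z_j,F_j)$ for which $Z_j$ meets $A_i$. By \eqref{eq:roundtrip}, such a $Z_j$ lies in $A_{i+1}$. Every other $Z_j$ lies in $B$, where Step 2 already provides a feasible potential. Lemma~\ref{lem:glue}, applied with $\psi_2$ and $\theta$ to $G$ without all discarded edges, yields the potential that we return.

\emph{Accounting.}
Each recursive call has at most $(1-\eta)m$ edges, so calls with edges occur on at most $J$ levels. A vertex is passed to at most two calls, and to two only if it lies in $A_{i+1}\setminus A_i$. The total numbers of vertices and of negative edges thus grow by a factor at most $1+\kappa$ per level, and by at most $(1+\kappa)^J<2$ overall. In terms of the initial graph, at most $J\cdot\kappa\cdot2k=k/2$ edges are discarded. A call on $N'$ vertices takes time $\hO(N'^2)$ apart from its recursive calls, and each level has at most $2N$ vertices. The total time is $\hO(N^2)$.
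\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Lemma~\ref{lem:halve}, pass to the reduced weights, and repeat. After $O(\log n)$ phases no edge is negative. Lemma~\ref{lem:dijkstra} then gives an order of the vertices in which each vertex comes after its parent in a shortest path tree from $s$. A sweep along this order, with singleton sets and the original weights, computes the distances.

Within a phase, every value derived from the weights is an integer combination of the weights at the start of the phase, divided by a polynomially bounded power of two. The stored exponents are therefore $O(\log^2n)$, as promised in \S\,\ref{sec:tapes}, and the final sweep involves no division. The tape machine runs in time $\hO(n^2)$. Lemma~\ref{lem:unroll} turns it into a non-adaptive program, and rescaling $\eps$ completes the proof.
\end{proof}

\section{Conclusions}

Single-source shortest paths with real weights can be computed deterministically and non-adaptively with $n^{2+o(1)}$ operations, and the exponent cannot be lowered. The optimality of Yen's order~\cite{HK} is thus a property of relaxations: with subtraction and conditional assignment, a fixed sequence can be shorter by a factor of almost $n$. The same program detects negative cycles, since its output is a feasible potential exactly when there is none. The hidden factors are large, and we make no claim of practicality.

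Three questions remain. Can the factor $n^\eps$ in Theorem~\ref{thm:main} be made polylogarithmic, as in Theorems~\ref{thm:nonneg} and~\ref{thm:int}? Is there a deterministic program of length $m^{1+o(1)}$ for sparse graphs given as lists of edges? Finally, does almost quadratic length still suffice if conditional assignment is replaced by the operation $\min$, with subtraction retained?

\paragraph{AI disclosure.} The results and the text of this paper were produced by an AI system.

\end{document}
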